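\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\CC{\mathbb{C}}
\newcommand\HH{\mathbb{H}}
\newcommand\OO{\mathbb{O}}
\newcommand\PP{\mathbb{P}}
\newcommand\fa{\mathfrak{a}}
\newcommand\KO{\mathrm{KO}}
\newcommand\TMF{\mathrm{TMF}}
\newcommand\MH{\mathrm{M}H}
\newcommand\SO{\mathrm{SO}}
\newcommand\Spin{\mathrm{Spin}}
\newcommand\String{\mathrm{String}}
\newcommand\MSpin{\mathrm{MSpin}}
\newcommand\MString{\mathrm{MString}}
\newcommand\Diff{\mathrm{Diff}}
\newcommand\id{\mathrm{id}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sign}{sign}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
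\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{\textbf{Real Vector Bundles and Elliptic Cohomology Classes\\ from Smooth Families of Manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Every real vector bundle over a finite CW-complex is, stably, the index bundle of the untwisted Dirac operator on a smooth fibre bundle of closed spin manifolds. After inverting $6$, every class in the $\TMF$-cohomology of a finite CW-complex is, up to a unit, the Witten genus of a smooth fibre bundle of closed string manifolds. Both results come from constructing, for every $N$, a spin manifold of $\hat A$-genus one and a string manifold of Witten genus $6^a\Delta^b$ that fibre over the $N$-sphere.
\end{abstract}

\tableofcontents

\section{Introduction}

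\subsection{Main results}

This paper shows that the Dirac operator, with no auxiliary bundle, already produces every stable real vector bundle.

Hu \cite{Hu} proved that real vector bundles over a finite complex $X$ are \emph{detected} by spin manifolds mapping into $X$: finitely many Dirac indices determine a bundle up to stable equivalence. He also suggested a parallel theory for topological modular forms and string manifolds. We ask whether the classes of these two theories are \emph{realized} by manifolds lying over $X$.

A \textbf{family} over $X$ is a smooth fibre bundle $E\to X$ with closed fibres. It is an \textbf{oriented}, \textbf{spin} or \textbf{string family} if its stable vertical tangent bundle carries such a structure. A spin family with $d$-dimensional fibres has a Dirac index
\[
\ind(E)\in\KO^{-d}(X).
\]
When $8$ divides $d$, this is the virtual real vector bundle of positive minus negative harmonic spinors on the fibres. We identify $\KO^{-d}$ with $\KO^{-d-8}$ by Bott periodicity.

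\begin{thmx}[Theorem \ref{KOthm}]\label{A}
Let $X$ be a finite CW-complex and $n$ an integer. Every class in $\KO^{-n}(X)$ is the Dirac index of a spin family over $X$ with simply connected fibres of dimension $\equiv n \bmod 8$. In particular, every real vector bundle over $X$ is stably the index bundle of such a family.
\end{thmx}

The point is that the base is prescribed and no fibre is singular. If singular fibres are allowed, the statement follows from the theorem of Hopkins and Hovey \cite{HH} that spin cobordism determines real K-theory. The work of Galatius and Randal-Williams \cite{GRW} supplies many smooth families, but only after the base is replaced by another space with the same homology and a different fundamental group.

Over a given base such as a sphere, examples are scarce. A spin family with compact connected structure group has constant index, by Atiyah and Hirzebruch \cite{AH}. The torsion classes in the K-theory of spheres were realized by Hitchin \cite{Hit} and by Crowley, Schick and Steimle \cite{CSS}. Hanke, Schick and Steimle \cite{HSS} realized some non-zero multiple of each non-torsion class of a sphere. Examples with specific fibres are given in \cite{KKRW,FR,MS}. Theorem \ref{A} needs no multiple and holds over every finite base.

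For topological modular forms, the index is replaced by the \textbf{Witten genus} $\sigma(E)\in\TMF^{-d}(X)$ of a string family, defined by the orientation of Ando, Hopkins and Rezk \cite{AHR}. Recall that
\[
\TMF_*[\tfrac16]=\ZZ[\tfrac16][c_4,c_6,\Delta^{-1}],\qquad 1728\,\Delta=c_4^3-c_6^2 .
\]

\begin{thmx}[Theorem \ref{TMFthm}]\label{B}
Let $X$ be a finite CW-complex and $y\in\TMF^{-n}(X)[\frac16]$. There are integers $a,b\ge0$ and a string family $E$ over $X$ with simply connected fibres such that $\sigma(E)=6^a\Delta^b\,y$ in $\TMF^*(X)[\frac16]$.
\end{thmx}

The factor $6^a\Delta^b$ is a unit. We do not settle the primes $2$ and $3$; see Remark \ref{primes}.

We reduce both theorems to the case where $X$ is a sphere of large dimension. There they become instances of a problem of Conner and Floyd \cite{CF}: which bordism classes contain a manifold that fibres over $S^N$?

\begin{thmx}[Theorems \ref{spinthm}, \ref{stringthm} and \ref{orthm}]\label{C}
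Let $N\ge1$.
\begin{enumerate}[label=(\roman*)]
\item Some closed spin manifold of $\hat A$-genus $1$ fibres over $S^N$.
\item Some closed string manifold with Witten genus of the form $6^a\Delta^b$ fibres over $S^N$.
\item A closed oriented manifold $M$ has signature zero if and only if, for some $a\ge0$ and $b\ge1$, the class $2^a[M]^b$ contains a manifold that fibres over $S^N$.
\end{enumerate}
\end{thmx}

As in \cite{HSS}, we build fibre bundles from normal maps by surgery and concordance theory. One usually removes the torsion obstructions in this process by passing to a multiple, which loses the integral information. We instead multiply by a manifold $B$ whose signature and Euler characteristic vanish. The product formulas of Sullivan and of Hatcher \cite{Hat} show that a power of $B$ kills every obstruction. The genus is not lost, because $B$ can be chosen with invertible genus. Tori play a similar role in the fibre smoothing theorem of Casson and Gottlieb \cite{CG}, but they kill the genus as well.

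For (i) we apply this to normal maps onto a product of spheres. For (ii) we use the flag manifold $\SO(2n+1)/T^n$. It fibres over $S^{2n}$, yet away from $2$ its fundamental cohomology class is a product of classes of degree two. This lets us assemble high powers of low-dimensional manifolds into a bundle over a high-dimensional sphere.

\subsection{Organization}

Section \ref{sec2} reduces the realization of cobordism classes by families to the case of spheres. Section \ref{sec3} turns normal maps into fibre bundles. Theorem \ref{C} is proved in Section \ref{sec4}. In Section \ref{sec5} we deduce Theorems \ref{A} and \ref{B}, and combine Theorem \ref{A} with Hu's theorem to describe $\KO(X)$ by families and their indices.

\section{Families and cobordism classes}\label{sec2}

Here we show that one fibre bundle over a large sphere can be used to remove the singular fibres from an arbitrary cobordism class.

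The letter $H$ stands for $\SO$, $\Spin$ or $\String$. We write $\MH$ for the Thom spectrum and $\Omega^H_*$ for the bordism ring. When smoothness is needed, we replace a finite complex by a homotopy equivalent compact manifold with boundary. Simply connected spaces are understood to be connected.

\subsection{Fibred classes}

An $H$-family $\pi:E\to X$ with $d$-dimensional fibres has a Pontryagin--Thom class
\[
[E/X]=\pi_!(1)\in\MH^{-d}(X).
\]
A class of this form is called \textbf{fibred}. The Witten genus of a string family is the image of $[E/X]$ under $\sigma:\MString\to\TMF$. By the index theorem for real families \cite{AS,LM}, the Dirac index of a spin family is the image of $[E/X]$ under $\hat{\mathcal A}:\MSpin\to\KO$.

Disjoint union, reversal of the $H$-structure and fibre product show that fibred classes are closed under sums, negatives and products. They are also closed under pull-back and under multiplication by $\Omega_*^H$. Finally, if $P$ is a closed $H$-manifold, then a family over $X\times P$ is also a family over $X$. So integration over $P$ preserves fibred classes.

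\begin{definition}
Let $\fa_N^H\subset\Omega_*^H$ be the graded ideal of classes represented by total spaces of smooth fibre bundles over $S^N$.
\end{definition}

Spheres carry their bounding stable framings, and $\iota_N\in\MH^N(S^N)$ denotes the reduced generator.

\begin{lemma}\label{ideal}
A class $\alpha$ lies in $\fa_N^H$ if and only if $\alpha\iota_N$ is fibred. Moreover $\fa_{N+1}^H\subset\fa_N^H$.
\end{lemma}

\begin{proof}
If an $H$-manifold $A$ fibres over $S^N$ with fibre $A_0$, then $A$ is an $H$-family and
\[
[A/S^N]=[A_0]+[A]\iota_N .
\]
Subtracting the constant family with fibre $A_0$ shows that $[A]\iota_N$ is fibred. Conversely, the total space of a family of class $\alpha\iota_N$ represents $\alpha$. For the last claim, pull back along a degree one map $S^N\times S^1\to S^{N+1}$ and integrate over $S^1$.
\end{proof}

\subsection{Reduction to spheres}

\begin{proposition}\label{reduction}
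Let $X$ be a finite CW-complex of dimension $k$, and let $x\in\MH^{-d}(X)$ with $d\ge0$. Suppose $N\ge d+2k+6$ and $\alpha\in\fa_N^H$ is homogeneous. Then $\alpha x$ is the class of an $H$-family over $X$. The family can be chosen to have simply connected fibres and to contain a trivial bundle of discs of full dimension.
\end{proposition}

\begin{proof}
By surgery below the middle dimension, there is a closed $H$-manifold $P$ of dimension $N+d$ whose normal structure $P\to BH$ is $(d+k+2)$-connected. In particular $P$ is simply connected. Let $P^\nu$ be the Thom spectrum of its stable normal bundle, of virtual rank zero. The map $P^\nu\to\MH$ is $(d+k+2)$-connected, so $x$ lifts to a map $\Sigma^dX_+\to P^\nu$.

By Atiyah duality, $P^\nu$ is the $(N+d)$-fold suspension of the Spanier--Whitehead dual of $P_+$, and $P^\nu\to\MH$ is the fundamental class of $P$. The lift is therefore adjoint to a stable map
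\[
g:(X\times P)_+\to S^N\qquad\text{with}\qquad \int_P g^*\iota_N=x .
\]
Since $k+N+d\le 2N-1$, Freudenthal's theorem represents $g$ by a map of spaces, which we take to be smooth. Since $k<N$, we may also take $g$ to be constant on $X\times D$ for a disc $D\subset P$.

By Lemma \ref{ideal} there is a non-empty family $A\to S^N$ of class $\alpha\iota_N$. Then $E=g^*A$ is a family over $X\times P$, hence over $X$, and $[E/X]=\pm\alpha x$. We fix the sign by reversing the $H$-structure if necessary.

Let $A_0$ be the fibre of $A$. The family $E$ contains the constant family with fibre $D\times A_0$. Each fibre of $E\to X$ is an $A_0$-bundle over the simply connected manifold $P$. So the inclusion of $D\times A_0$ into it is bijective on components and surjective on fundamental groups. Hence $H$-surgeries on $0$-spheres and circles, performed in the constant part and identically in all fibres, make the fibres simply connected. Their traces form a family of $H$-bordisms, so the class is unchanged. The constant part still contains a disc.
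\end{proof}

\section{From normal maps to fibre bundles}\label{sec3}

We prove that a normal map onto a bundle over a sphere becomes bordant to a bundle, after multiplication by a power of a suitable manifold.

\subsection{Concordances and products}

For a compact manifold $W$, let $\Diff_\partial(W)$ be the group of diffeomorphisms that are the identity near $\partial W$. Let $C(W)$ be the group of \textbf{concordances}: diffeomorphisms $F$ of $W\times[0,1]$ that are the identity near $W\times0\cup\partial W\times[0,1]$ and have the form $F_1\times\id$ near $W\times1$. There is a fibre sequence
\begin{equation}\label{conc}
\Diff_\partial(W\times[0,1])\to C(W)\to\Diff_\partial(W).
\end{equation}
Its connecting map sends a loop of diffeomorphisms of $W$ to the corresponding level-preserving diffeomorphism of $W\times[0,1]$.

The next lemma is a case of Hatcher's product formula \cite{Hat}. We include the argument.

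\begin{lemma}\label{hatcher}
Let $B$ be a closed connected oriented manifold with $\chi(B)=0$. Then $F\mapsto F\times\id_B$ induces the trivial map $\pi_qC(W)\to\pi_qC(W\times B)$ for all $q\ge0$.
\end{lemma}

\begin{proof}
Let $A\subset B$ be a compact submanifold of codimension zero. Let $U\subset B\times[0,1]$ be $A\times[\frac12,1]$ with the corner $\partial A\times\frac12$ rounded, and let $\Sigma$ be the frontier of $U$. Choose an outer collar $[0,1]\times\Sigma$ of $U$, with $\Sigma=1\times\Sigma$, that misses $B\times 0$ and meets $B\times1$ in $[0,1]\times\partial\Sigma$. For $F\in C(W)$ define a concordance of $W\times B$ by
\[
s_A(F)=
\begin{cases}
F_1\times\id_U&\text{on }W\times U,\\
F\times\id_\Sigma&\text{on }W\times[0,1]\times\Sigma,\\
\id&\text{elsewhere.}
\end{cases}
\]
The homotopy class of $s_A:C(W)\to C(W\times B)$ depends only on the isotopy class of $A$. The map $s_\varnothing$ is constant, and $s_B$ is homotopic to $F\mapsto F\times\id_B$.

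Suppose $A'\subset B$ is obtained from $A$ by attaching an $i$-handle. Choose an oriented chart around the handle in which $A$ and $A'$ are standard. Choose the two collars to be standard in the chart and to agree outside a compact part of it. Then $s_{A'}(F)\,s_A(F)^{-1}$ is supported over the chart, where it is given by a formula depending only on $i$. Any two oriented discs in $B$ are isotopic. So the homotopy class $\tau_i$ of the map $F\mapsto s_{A'}(F)\,s_A(F)^{-1}$ depends only on $i$.

Attaching a cancelling pair of handles does not change the isotopy class of $A$. Hence $\tau_{i+1}\tau_i=1$ in the group of based homotopy classes of maps $C(W)\to C(W\times B)$, and so $\tau_i=\tau_0^{(-1)^i}$. A handle decomposition of $B$ now gives $s_B\simeq\tau_0^{\chi(B)}=1$.
\end{proof}

\begin{corollary}\label{level}
Let $B$ be as in Lemma \ref{hatcher}, let $M$ be closed, and let $\varphi\in\Diff_\partial(D^r\times M)$. Then $\varphi\times\id_{B^r}$ is isotopic, relative to the boundary, to a diffeomorphism commuting with the projection to $D^r$.
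\end{corollary}

\begin{proof}
We claim that for $0\le q\le r$, the isotopy class of $\varphi\times\id_{B^q}$ is the image, under iterated connecting maps of \eqref{conc}, of some
\[
\psi_q\in\pi_q\Diff_\partial(D^{r-q}\times M\times B^q).
\]
Take $\psi_0=[\varphi]$. Given $\psi_q$ with $q<r$, put $W=D^{r-q-1}\times M\times B^q$. By Lemma \ref{hatcher}, the image of $\psi_q\times\id_B$ in $\pi_qC(W\times B)$ is trivial. Exactness provides $\psi_{q+1}$. The case $q=r$ is the corollary.
\end{proof}

\subsection{The fibring theorem}

\begin{definition}
A closed $H$-manifold is \textbf{neutral} if it is simply connected, has dimension $4m\ge8$, and has signature and Euler characteristic zero.
\end{definition}

\begin{lemma}\label{neutral}
Every class of signature zero in $\Omega^H_{4m}$, $m\ge2$, has a neutral representative.
\end{lemma}

\begin{proof}
Surgery gives a simply connected representative. Its Euler characteristic has the parity of its signature, so it is even. Connected sum with $S^2\times S^{4m-2}$ raises it by $2$, and connected sum with $S^3\times S^{4m-3}$ lowers it by $2$.
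\end{proof}

By a \textbf{normal $H$-map} we mean a degree one normal map $K'\to K$ with an $H$-structure on the target bundle. Then $K'$ is an $H$-manifold, and normal bordisms are $H$-bordisms.

We use simply connected surgery \cite{Bro}. In dimensions at least $5$, a normal map that is a homotopy equivalence on the boundary has a single obstruction to being normally bordant, relative to the boundary, to a homotopy equivalence. It is one eighth of a difference of signatures in dimensions $0\bmod4$, an Arf invariant in dimensions $2\bmod 4$, and zero otherwise. It is additive under gluing. Taking the product with a closed simply connected $4m$-manifold $B$ multiplies it by $\sign(B)$ in the first case and by $\chi(B)$ in the second. So the product with a neutral manifold kills it.

\begin{theorem}\label{fibring}
Let $N\ge3$, and let $K\to S^N$ be a smooth fibre bundle with closed simply connected fibre. Let $f:K'\to K$ be a normal $H$-map and $B$ a neutral $H$-manifold. Then
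\[
[K']\cdot[B]^N\in\fa_N^H .
\]
\end{theorem}

\begin{proof}
Let $M$ be the fibre. Make $f$ transverse to $M$, with preimage $M'$. Write $S^N=D_-\cup D_+$, where $D_-$ is a small disc over which $f$ is the product of $\id_{D_-}$ with the normal map $M'\to M$.

The product $M'\times B\to M\times B$ is normally bordant to a homotopy equivalence $h:M_1\to M\times B$. Extend this bordism to the whole of $K'\times B$. We obtain a normal map to $K\times B$, normally bordant to $f\times\id_B$, that equals $\id\times h$ over $D_-$.

Its part over $D_+$ has the simply connected target $D_+\times M\times B$ and is a homotopy equivalence on the boundary. By additivity, its surgery obstruction is that of $f\times\id_B$, which is zero. So $K'\times B$ is $H$-bordant to a manifold
\[
K_1=(D_-\times M_1)\cup K_+,\qquad \partial K_+=S^{N-1}\times M_1,
\]
in which $\mathrm{pt}\times M_1\subset K_+$ is a homotopy equivalence.

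Cut $S^{N-1}$ into two polar discs and an equatorial band. This exhibits $K_+$ as a simply connected relative $h$-cobordism from $D^{N-1}\times M_1$ to itself, of dimension greater than $5$. It is therefore a product. Hence $K_1$ is diffeomorphic to
\[
E(\varphi)=(D^N\times M_1)\cup_\varphi(D^N\times M_1)
\]
for some $\varphi\in\Diff_\partial(D^{N-1}\times M_1)$, extended by the identity to $S^{N-1}\times M_1$.

Now $E(\varphi)\times B^{N-1}=E(\varphi\times\id_{B^{N-1}})$. By Corollary \ref{level}, the gluing map of this manifold is isotopic to one that commutes with the projection to $S^{N-1}$. So $K_1\times B^{N-1}$ is the total space of a smooth bundle over $S^N$. Its bordism class is $[K'][B]^N$.
\end{proof}

\section{Manifolds that fibre over spheres}\label{sec4}

We now prove Theorem \ref{C}. For the first two parts we apply Theorem \ref{fibring} to products of spheres and to flag manifolds. By Lemma \ref{ideal} we may enlarge $N$ whenever convenient. In this section $\sigma$ denotes the Witten genus with values in modular forms, so it vanishes on torsion.

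\subsection{Bordism classes of normal maps}

Let $Y$ be a $7$-connected finite complex. A based map $\xi:Y\to G/O$ consists of a vector bundle $V$ of some large rank $r$ and a map $t$ from its Thom space to $S^r$ of degree one on each fibre. The oriented bundle $V$ has a unique string structure, hence a Thom class $U_V$ in $\MString$-cohomology. Define
\[
u(\xi)\in\MString^0(Y)\qquad\text{by}\qquad t^*\iota_r=u(\xi)\,U_V .
\]
This class is natural in $Y$, equals $1$ at the base point, and satisfies
\begin{equation}\label{exp}
u(\xi+\xi')=u(\xi)\,u(\xi')
\end{equation}
for the Whitney sum on $G/O$.

Let $K$ be a closed stably framed manifold with a map $c:K\to Y$. Pull $V$ and $t$ back to $K$ and take the transverse preimage of a point of $S^r$. This gives a normal $\String$-map $K_\xi\to K$, and by construction
\begin{equation}\label{class}
[K_\xi]=\int_K c^*u(\xi)\in\Omega_*^{\String}.
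\end{equation}

For $i\ge2$ choose $\gamma_i\in\pi_{4i}(G/O)$ generating this group modulo torsion. Then $u(\gamma_i)=1+[P_i]\iota_{4i}$, where $P_i$ is a closed almost framed $4i$-manifold. Let $\nu_i$ be the numerator of $B_{2i}/4i$, where $B_{2i}$ is the Bernoulli number. By Milnor and Kervaire \cite{MK}, together with the order of the image of $J$ \cite{Ada,Qui},
\begin{equation}\label{ahat}
\hat A(P_i)=\pm\nu_i\quad(i\text{ even}),\qquad \hat A(P_i)=\pm2\nu_i\quad(i\text{ odd}).
\end{equation}
Here $\nu_2$ and $\nu_3$ are $\pm1$. Modular forms of weight $4$, $6$ or $8$ are determined by their constant terms, and the constant term of the Witten genus is $\hat A$. So with suitable signs for $\gamma_2$ and $\gamma_3$,
\begin{equation}\label{witten}
\hat A(P_2)=1,\qquad \sigma(P_2)=c_4,\qquad\sigma(P_3)=2c_6 .
\end{equation}

\begin{lemma}\label{bott}
There is a neutral spin $8$-manifold with $\hat A$-genus $1$. There is a neutral string $48$-manifold with Witten genus $2^{16}3^6\Delta^2$.
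\end{lemma}

\begin{proof}
The projective planes $\HH\PP^2$ and $\OO\PP^2$ have signature $1$. Their $\hat A$-genera vanish because they have positive scalar curvature. The second is a string $16$-manifold, so $\sigma(\OO\PP^2)=0$.

Put $\beta=(4[P_2]^3-[P_3]^2)^2$, so that $\sigma(\beta)=(4\cdot1728\,\Delta)^2=2^{16}3^6\Delta^2$. Apply Lemma \ref{neutral} to the classes
\[
[P_2]-\sign(P_2)[\HH\PP^2]\qquad\text{and}\qquad\beta-\sign(\beta)[\OO\PP^2]^3.\qedhere
\]
\end{proof}

\subsection{Spin manifolds}

\begin{theorem}[Theorem \ref{C}(i)]\label{spinthm}
For every $N$, the ideal $\fa_N^{\Spin}$ contains a class of dimension divisible by $8$ with $\hat A$-genus $1$.
\end{theorem}

\begin{proof}
Assume $N\ge3$, and let $B$ be the spin manifold of Lemma \ref{bott}. For even $i$ with $4i\ge N+2$, take $K=S^N\times S^{4i-N}$, a degree one map $c:K\to S^{4i}$, and $\xi=\gamma_i$. By \eqref{class} we have $[K_\xi]=[P_i]$. Theorem \ref{fibring} gives
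\[
[P_i][B]^N\in\fa_N^{\Spin},
\]
and this class has $\hat A$-genus $\pm\nu_i$.

Fix such an $i$. Choose an even $j\ge i$ such that $p-1$ divides $2j$ for every prime $p$ dividing $\nu_i$. By the von Staudt--Clausen theorem, each such $p$ divides the denominator of $B_{2j}$. So $\nu_i$ and $\nu_j$ are coprime. The classes
\[
[P_i][B]^{N+(j-i)/2}\qquad\text{and}\qquad[P_j][B]^N
\]
lie in $\fa_N^{\Spin}$ and have the same dimension $4j+8N$. An integer combination of them has $\hat A$-genus $1$.
\end{proof}

\subsection{Flag manifolds and string manifolds}

Let $T^n\subset\SO(2n)\subset\SO(2n+1)$ be the standard maximal torus, and put
\[
K_n=\SO(2n+1)/T^n .
\]
This manifold has dimension $2n^2$ and a cell structure with only even cells. It is stably framed, because it is a regular adjoint orbit and so has trivial normal bundle in the Lie algebra. It fibres over $S^{2n}=\SO(2n+1)/\SO(2n)$ with simply connected fibre $\SO(2n)/T^n$.

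Let $x_1,\dots,x_n\in H^2(K_n;\ZZ)$ correspond to the standard characters of $T^n$. By Borel \cite{Bor}, $H^*(K_n;\ZZ[\frac12])$ is the quotient of $\ZZ[\frac12][x_1,\dots,x_n]$ by the elementary symmetric functions of the $x_j^2$. Its top degree is generated by the monomial
\[
\mu=x_1^{2n-1}x_2^{2n-3}\cdots x_n,
\]
which has $n^2$ factors. Therefore
\begin{equation}\label{mu}
\int_{K_n}\mu=\pm(\text{a power of }2).
\end{equation}

\begin{proposition}\label{flag}
Let $n$ be divisible by $6$, let $i\in\{2,3\}$, and put $e=n^2/2i$. There is an integer combination of classes $[K']$, where $K'\to K_n$ are normal $\String$-maps, whose Witten genus is $\pm2^a\sigma(P_i)^e$ for some $a\ge 0$.
\end{proposition}

\begin{proof}
Let $c:K_n\to Y$ collapse the $(4i-2)$-skeleton. Then $Y$ is $(4i-1)$-connected, has only even cells, and $H^{4i}(Y;\ZZ)=H^{4i}(K_n;\ZZ)$. Restriction to the bottom cells defines a homomorphism
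\[
\ell:[Y,G/O]\to H^{4i}\big(Y;\pi_{4i}(G/O)/\text{torsion}\big)=H^{4i}(K_n;\ZZ),
\]
where the coefficient group is identified with $\ZZ$ by $\gamma_i$.

We claim the cokernel of $\ell$ is a finite $2$-group. Let $p$ be an odd prime. By Sullivan's splitting \cite[Chapter 5]{MM}, the localization $(G/O)_{(p)}$ is the product of $B\SO_{(p)}$ and a space with finite homotopy groups. So the composite
\[
BU_{(p)}\to B\SO_{(p)}\to(G/O)_{(p)}
\]
is an isomorphism on $\pi_{4i}$ modulo torsion. Every map from the $4i$-skeleton of $Y$ to $BU_{(p)}$ extends over $Y$, because the cells of $Y$ are even and the odd homotopy groups of $BU$ vanish. Hence $\ell$ is onto after localization at $p$. This proves the claim.

Write $\mu=\mu_1\cdots\mu_e$, where each $\mu_s$ is a monomial with $2i$ factors. By the claim there are $m\ge0$ and $\xi_1,\dots,\xi_e\in[Y,G/O]$ with $\ell(\xi_s)=2^m\mu_s$. For $S\subset\{1,\dots,e\}$ let $K_S\to K_n$ be the normal map associated with $\sum_{s\in S}\xi_s$. By \eqref{exp} and \eqref{class},
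\begin{equation}\label{alternating}
\sum_S(-1)^{e-|S|}[K_S]=\int_{K_n}\prod_{s=1}^e c^*\big(u(\xi_s)-1\big).
\end{equation}

Each factor on the right vanishes on the $(4i-1)$-skeleton. By naturality of $u$, its leading term in $H^{4i}(K_n;\Omega_{4i}^{\String})$ is $2^m\mu_s\otimes[P_i]$ modulo torsion. The Atiyah--Hirzebruch filtration is multiplicative, and $4ie=\dim K_n$. So the product lies in the top filtration, with leading term $2^{me}\mu\otimes[P_i]^e$ modulo torsion. The Witten genus of \eqref{alternating} is therefore
\[
2^{me}\,\sigma(P_i)^e\int_{K_n}\mu,
\]
and \eqref{mu} finishes the proof.
\end{proof}

\begin{theorem}[Theorem \ref{C}(ii)]\label{stringthm}
For every $N$, the ideal $\fa_N^{\String}$ contains a class with Witten genus $6^a\Delta^b$ for some $a,b\ge0$.
\end{theorem}

\begin{proof}
We may assume $N=2n$ with $n$ divisible by $6$. By \eqref{witten}, the Witten genus maps $\Omega_*^{\String}[\frac16]$ onto $\ZZ[\frac16][c_4,c_6]$. So the image $I$ of $\fa_N^{\String}[\frac16]$ is a graded ideal in this ring.

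Apply Theorem \ref{fibring} to each normal map in Proposition \ref{flag}, with $B$ the string manifold of Lemma \ref{bott}. We find that $I$ contains
\[
c_4^{\,n^2/4}\Delta^{2N}\qquad\text{and}\qquad c_6^{\,n^2/6}\Delta^{2N}.
\]
Since $1728\Delta=c_4^3-c_6^2$, some power of $\Delta$ lies in the ideal $(c_4^{\,n^2/4},c_6^{\,n^2/6})$. Hence $\Delta^b\in I$ for some $b$. Clearing denominators gives the theorem.
\end{proof}

\subsection{Oriented manifolds}

In the oriented case the flag manifold can be used without any surgery.

\begin{lemma}\label{circle}
Let $F$ be a closed oriented manifold with a circle action, and let $Q=S^3\times_{S^1}F$ be the associated bundle over $S^2$. Then $2^a[Q]^{n^2}\in\fa_{2n}^{\SO}$ for some $a$.
\end{lemma}

\begin{proof}
Let $E_j\to K_n$ be the $F$-bundle associated with the circle bundle of Euler class $x_j$. The class $z_j=[E_j/K_n]-[F]$ is fibred. It vanishes on the $1$-skeleton and has leading term $\pm x_j\otimes[Q]$, as one sees by restricting the universal bundle over $\CC\PP^\infty$ to $\CC\PP^1$. So
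\[
\int_{K_n}z_1^{2n-1}z_2^{2n-3}\cdots z_n=\pm[Q]^{n^2}\int_{K_n}\mu .
\]
The left side is represented by a manifold that fibres over $K_n$, hence over $S^{2n}$. Now use \eqref{mu}.
\end{proof}

The generators in the next lemma are those of Buchstaber and Ray \cite{BR}.

\begin{lemma}\label{generators}
One has $\Omega_*^{\SO}[\frac12]=\ZZ[\frac12][\CC\PP^2,q_2,q_3,\dots]$, where each $q_k$ has dimension $4k$ and is an integer combination of manifolds $Q$ as in Lemma \ref{circle}.
\end{lemma}

\begin{proof}
Let $2\le i\le k$ and $j=2k+1-i$. Let $Y_i$ be the manifold of sequences of complex lines
\[
L_1\subset\CC^2,\qquad L_r\subset L_{r-1}\oplus\CC e_{r+1}\subset\CC^{r+1}\quad(2\le r\le i).
\]
The map $L_i:Y_i\to\CC\PP^i$ has degree one. Let $Q_{ij}\subset Y_i\times\CC\PP^j$ consist of such a sequence together with a line in $\CC^{j+1}$ orthogonal to $L_i$. The group $\mathrm{SU}(2)$ acts on $Q_{ij}$ through $\CC^2$, and $L_1:Q_{ij}\to\CC\PP^1$ is equivariant. So $Q_{ij}$ has the required form.

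The manifold $Q_{ij}$ is the transverse zero set of a section of a line bundle with first Chern class $\pm v\pm w$, where $v$ and $w$ are the hyperplane classes of $\CC\PP^i$ and $\CC\PP^j$. Since $2k$ exceeds both $i$ and $j$, only this line bundle contributes to the power sum Pontryagin number $s_k$. Thus
\[
s_k(Q_{ij})=\pm\binom{2k+1}{i}.
\]

Let $p$ be an odd prime. If $2k+1$ is a power of $p$, the least $p$-adic valuation of these numbers is $1$. Otherwise it is $0$ by Lucas's theorem, because the odd number $2k+1\ge5$ is neither $3$ nor of the form $p^s+1$. These are the conditions of Milnor's criterion for a polynomial generator \cite{Sto}. So a suitable integer combination of the $Q_{ij}$ can be taken for $q_k$.
\end{proof}

\begin{theorem}[Theorem \ref{C}(iii)]\label{orthm}
Let $N\ge1$. A closed oriented manifold $M$ has signature zero if and only if $2^a[M]^b\in\fa_N^{\SO}$ for some $a\ge0$ and $b\ge1$.
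\end{theorem}

\begin{proof}
A bundle over $S^N$ is a union of two copies of $D^N\times(\text{fibre})$. Its signature vanishes by Novikov additivity. This gives one direction.

It also shows that each $q_k$ has signature zero. So a homogeneous class of signature zero lies in the ideal $(q_2,q_3,\dots)$ of $\Omega_*^{\SO}[\frac12]$. By Lemmas \ref{ideal} and \ref{circle}, this ideal is contained in the radical of $\fa_N^{\SO}[\frac12]$.
\end{proof}

\section{Realization theorems}\label{sec5}

It remains to put Proposition \ref{reduction} together with the manifolds of Section \ref{sec4}.

\subsection{Proof of Theorem \ref{A}}

\begin{theorem}[Theorem \ref{A}]\label{KOthm}
Let $X$ be a finite CW-complex and $y\in\KO^{-n}(X)$. There is a spin family $E$ over $X$ with simply connected fibres of dimension $\equiv n\bmod8$ such that $\ind(E)=y$. It can be chosen to contain a trivial bundle of discs of full dimension. If $y$ vanishes at every point of $X$, the fibre can be chosen to depend only on $n$ and $\dim X$.
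\end{theorem}

\begin{proof}
Hopkins and Hovey \cite{HH} proved that
\[
\MSpin_*(Z)\otimes_{\Omega_*^{\Spin}}\KO_*\to\KO_*(Z)
\]
is an isomorphism for every spectrum $Z$. Take $Z$ to be the dual of $X_+$. The map $\Omega_m^{\Spin}\to\KO_m$ is onto for $m\ge0$. So, up to Bott periodicity, $y=\hat{\mathcal A}(x)$ for some $x\in\MSpin^{-d}(X)$ with $d\ge0$ and $d\equiv n\bmod 8$.

Let $N\ge d+2\dim X+6$, and let $\alpha\in\fa_N^{\Spin}$ be the class of Theorem \ref{spinthm}. By Proposition \ref{reduction}, $\alpha x=[E/X]$ for a family $E$ of the required kind. Since $\hat{\mathcal A}(\alpha)$ is a power of the Bott class, $\ind(E)=y$.

For the last statement, let $k=\dim X$. Apply the above to the tautological class on a finite $k$-skeleton of the base point component of $\Omega^{\infty+n}\KO$. Every class $y$ in question is pulled back from this one.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

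\begin{theorem}[Theorem \ref{B}]\label{TMFthm}
Let $X$ be a finite CW-complex and $y\in\TMF^{-n}(X)[\frac16]$. There is a string family $E$ over $X$ with simply connected fibres such that $\sigma(E)=6^a\Delta^by$ in $\TMF^*(X)[\frac16]$ for some $a,b\ge0$.
\end{theorem}

\begin{proof}
The homotopy of $\MString[\frac16]$ is concentrated in even degrees \cite{Hov}. So there is a map of ring spectra $\mathrm{MU}\to\MString[\frac16]$. Its composite with $\sigma$ is a complex orientation of $\TMF[\frac16]$. This theory is Landweber exact, so by \cite{Lan} the map
\[
\mathrm{MU}^*(X)\otimes_{\mathrm{MU}^*}\TMF^*[\tfrac16]\to\TMF^*(X)[\tfrac16]
\]
is an isomorphism. In particular $y$ is a $\TMF^*[\frac16]$-linear combination of classes coming from $\MString^*(X)$. By \eqref{witten}, the coefficients become Witten genera of string manifolds after multiplication by powers of $6$ and $\Delta$. Hence
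\[
\sigma(x)=6^{a'}\Delta^{b'}y
\]
for some $x\in\MString^{-d}(X)$ with $d\ge0$.

Let $N\ge d+2\dim X+6$, and let $\alpha\in\fa_N^{\String}$ be the class of Theorem \ref{stringthm}. By Proposition \ref{reduction}, $\alpha x$ is the class of a string family with simply connected fibres. Its Witten genus has the stated form.
\end{proof}

\begin{remark}\label{primes}
Apart from Landweber exactness, we invert $6$ for two reasons. At the prime $2$, the number in \eqref{mu} is not a unit. At the primes $2$ and $3$, the forms $c_4$ and $c_6$ both vanish at the supersingular elliptic curve. We do not know whether every sphere is the base of a bundle whose total space is a string manifold with Witten genus exactly a power of $\Delta$.
\end{remark}

\subsection{Consequences and examples}

Hu's theorem \cite{Hu} provides a finite set of spin cycles and $\ZZ_k$-spin cycles $f:C\to X$, called a characteristic variety, on which the Dirac pairings determine every class in $\KO(X)$. Let $E$ be a spin family over $X$ with fibre dimension divisible by $8$. Then $f^*E$ is a closed spin manifold or a spin $\ZZ_k$-manifold. Since $\hat{\mathcal A}$ is multiplicative, its untwisted index is the pairing of $C$ with $\ind(E)$. Call two such families \textbf{numerically equivalent} if these finitely many indices agree.

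\begin{corollary}
The index bundle induces a bijection from the numerical equivalence classes of spin families over $X$, with fibre dimension divisible by $8$, onto $\KO(X)$.
\end{corollary}

\begin{proof}
By Hu's theorem, two families are numerically equivalent exactly when their index bundles agree in $\KO(X)$. Surjectivity is Theorem \ref{KOthm}.
\end{proof}

\begin{example}[Classifying spaces]
Fix $k$ and take $n=0$ in the last part of Theorem \ref{KOthm}. We obtain a closed simply connected spin manifold $M$ with a disc $D\subset M$ such that the index map
\[
B\Diff(M,D)\to BO
\]
has a homotopy section over the $k$-skeleton. Here $\Diff(M,D)$ is the group of diffeomorphisms fixing $D$ pointwise. No plus construction or group completion is involved.
\end{example}

\begin{example}[Positive scalar curvature]
Fix $n$ and $k$, and let $M^d$ be the fibre in the last part of Theorem \ref{KOthm}. Its own index vanishes, so it has a metric $g$ of positive scalar curvature by Stolz \cite{Stolz}. Let $\mathcal R^+(M)$ be the space of all such metrics. Hitchin's composite \cite{Hit}
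\[
\pi_i\Diff(M,D)\to\pi_i(\mathcal R^+(M),g)\to\KO_{d+i+1}
\]
of the orbit map and the index difference is, up to sign, the index of the associated family over $S^{i+1}$. It is therefore \emph{onto} for every $i<k$. In \cite{HSS} the image was shown to be non-zero for suitable manifolds, in a given degree where the target is $\ZZ$.
\end{example}

\end{document}
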